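\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frac}{\mathrm{Frac}}
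\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\tl}{\mathrm{tl}}
\newcommand{\co}{\mathrm{c}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak\smallskip\noindent}

\begin{document}
\title{The geometric Bombieri--Lang conjecture in characteristic $p$ for ramified covers of abelian varieties of arbitrary trace}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a projective variety with a finite map to an abelian variety $A$ over a function field of characteristic $p>0$. We prove that $X$ has only finitely many rational points outside the closure of the images of abelian varieties and of constant varieties. If no isogeny factor of $A$ is defined over a finite field, we prove, up to purely inseparable maps, the stronger statement that Gao obtained in characteristic $0$. The trace of $A$ is arbitrary, and the map may be inseparable or wildly ramified. The proof replaces entire curves by points over an ultrapower, and compares two estimates for radii of convergence.
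\end{abstract}

\tableofcontents

\section{Introduction}
The Bombieri--Lang conjecture extends the Mordell conjecture to every dimension: rational points should accumulate only along images of abelian varieties. Over a function field $K/k$, varieties defined over $k$ are a second source of points, and the geometric Bombieri--Lang conjecture says that there is no third. We start from its formulation by Xie and Yuan \cite[Conjecture 1.1]{XY1}, which is stated in characteristic $0$.

In characteristic $0$, the classical cases are curves \cite{Man,Gra}, varieties with ample cotangent bundle \cite{Nog}, and subvarieties of abelian varieties \cite{Bui,Hru}. For a variety $X$ with a finite map to an abelian variety $A$, Xie and Yuan treated hyperbolic $X$ in \cite{XY1} and traceless $A$ in \cite{XY2}, and Gao \cite{Gao1} removed both hypotheses. See \cite{Xie} for a survey and \cite{Gao2} for related height inequalities. These proofs for covers pass through entire curves. A proof of the Bombieri--Lang conjecture over finitely generated fields of characteristic $0$ has also just been announced \cite{OAI}.

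In characteristic $p$, the published results known to us concern curves \cite{Sam}, subvarieties of abelian varieties \cite{AV,Hru}, and varieties with ample cotangent bundle \cite{GR}. Being of general type is no longer a sufficient hypothesis \cite{Vol}, and Frobenius produces points of unbounded height on varieties defined over finite fields.

This article treats finite covers of abelian varieties of arbitrary trace in characteristic $p$. As in \cite{Gao1}, most of the difficulty comes from the trace. We state the results in \S\ref{results} and describe the proof in \S\S\ref{setup}--\ref{difficulties}.

\subsection{The main results}\label{results}
Let $k$ be a perfect field of characteristic $p>0$, and let $K$ be a finitely generated extension in which $k$ is algebraically closed. For a projective variety $X$ over $K$, consider the non-constant rational maps $W\dashrightarrow X_{\ol K}$. The \emph{special set} $\Sp(X)$ is the Zariski closure of the union of their images as $W$ runs over abelian varieties. We define $\Sp^{+}(X)$ in the same way, allowing also all varieties $W$ defined over $\ol k$. A \emph{finite-field factor} of an abelian variety $A$ is a simple isogeny factor of $A_{\ol K}$ which is isogenous to an abelian variety defined over $\ol\FF_p$.

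\begin{theorem}\label{main}
Let $X$ be a projective variety over $K$ and let $f\colon X\to A$ be a finite morphism to an abelian variety without finite-field factors. Then the height is bounded on $(X\setminus\Sp(X))(K)$.

Moreover, let $Z$ be the Zariski closure of this set. There are closed subvarieties $Z_1,\dots,Z_r$ of $Z$, among them all its irreducible components, normal projective $k$-varieties $T_i$, and finite surjective $K$-morphisms $\varphi_i\colon T_{i,K}\to Z_i$ such that:
\begin{enumerate}[label=\normalfont(\arabic*),leftmargin=*]
\item each $\varphi_i$ induces a purely inseparable extension of function fields;
\item $(X\setminus\Sp(X))(K)\subseteq\bigcup_i\varphi_i(T_i(k))$.
\end{enumerate}
\end{theorem}

In characteristic $0$ the hypothesis on $A$ would be empty, and (1) would say that $T_{i,K}$ is the normalization of $Z_i$. So this is the counterpart of \cite[Theorem 1.1]{Gao1}. The variety $A$ is allowed to be constant. The hypothesis is sharp: if $K\neq k$ and $A$ has a finite-field factor, the conclusion fails for a variety finite over $A^3$, after a finite extension of $K$ (Example \ref{example}). The next theorem needs no hypothesis on $A$.

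\begin{theorem}\label{main2}
Let $X$ be a projective variety over $K$ with a finite morphism to an abelian variety. Then $(X\setminus\Sp^{+}(X))(K)$ is finite.
\end{theorem}

This is a characteristic $p$ form of the variant of the conjecture in \cite{XY1} in which constant subvarieties are added to the special set; here constancy is taken over $\ol K$. When $A$ has a finite-field factor, we do not describe the points inside $\Sp^+(X)$.

\begin{corollary}\leavevmode
\begin{enumerate}[label=\normalfont(\arabic*),leftmargin=*]
\item Let $K$ be finitely generated over $\FF_p$ and let $X$ be finite over an abelian variety over $K$. Then $X(K')$ is finite for all finitely generated $K'/K$ if and only if $X_{\ol K}$ receives no non-constant map from an abelian variety or from a curve defined over $\ol\FF_p$.
\item Let $k=\ol k$, let $X_0$ be finite over an abelian variety over $k$ without finite-field factors, and let $B$ be a smooth projective curve over $k$. The morphisms $B\to X_0$ with image not contained in $\Sp(X_0)$ have bounded degree.
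\end{enumerate}
\end{corollary}
\begin{proof}
Both special sets commute with extension of $K$, by spreading out. For (1), apply Theorem \ref{main2} with $k$ finite. For the converse, use the multiples, or the Frobenius iterates, of a generic point. For (2), apply Theorem \ref{main} to $X_{0,k(B)}$.
\end{proof}

\subsection{Basic setups}\label{setup}
From here until \S\ref{final}, $k$ is algebraically closed and $K=k(B)$ for a smooth projective curve $B$.

We use ultrapowers, in the manner of Robinson and Roquette \cite{RR}. Fix a non-principal ultrafilter on $\NN$, and write ${}^*S$ for the ultrapower of $S$. Put $\bk={}^*k$ and $\bK={}^*K$. A sequence in $X(K)$ defines a single point of $X(\bK)$, its \emph{limit point}. Let $\bK^\sep\subseteq\Omega$ be the separable and algebraic closures of $\bK$ in ${}^*\ol K$. For $a,b\in{}^*\mathbb R$ we write $a=O(b)$ if $|a|\le Nb$ for some $N\in\NN$, and $a=o(b)$ if $N|a|\le b$ for all $N\in\NN$. We call $a$ \emph{finite} if $a=O(1)$.

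A finite extension of $\bK$ is an ultraproduct of extensions of $K$ of one fixed degree. So a finite tuple $u$ in $\Omega$ has a Weil height $h(u)\in{}^*\mathbb R$, and the field $\bK(u)$ has a genus. Let $g(u)$ be one plus this genus. It is unchanged by purely inseparable extensions. We have $h(u')=O(h(u)+1)$ whenever $u'$ is algebraic over $\bk K(u)$. Castelnuovo's inequality gives
\begin{equation}\label{castelnuovo}
g(u)=O(h(u)+1),\qquad g(u,u')=O(g(u)+g(u')),
\end{equation}
with constants depending only on $K$ and on the lengths and degrees of the tuples.

A \emph{scale} is an infinite positive $\eta\in{}^*\mathbb R$. Four fields will be used throughout:
\begin{align*}
F_0&=\{u\in\bK^\sep: h(u)=O(1)\}=(\bk K)^\sep, &
\CC&=\textstyle\bigcap_{n\in\NN}(\bK^\sep)^{p^n},\\
F=F_\eta&=\{u\in\bK^\sep: h(u)=o(\eta)\}, &
\CK=\CK_\eta&=\{u\in\Omega: g(u)=o(\eta)\}.
\end{align*}
An object is \emph{small} if it is defined over $\ol F$, and \emph{horizontal} if it is defined over the algebraically closed field $\CC$. The perfect field $\CK$ contains $\bK$ and $\ol F$. It also contains every horizontal $u$ of height $O(\eta)$, by \eqref{castelnuovo} applied to the roots $u^{1/p^n}$.

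Let $A$ be an abelian variety over $F_0$. A point $P\in A(\bK^\sep)$ is \emph{thin} if $P\in A(F_0)+p^nA(\bK^\sep)$ for all $n\in\NN$. Limit points are thin. Let $\wt P$ be the set of all \emph{division points} of $P$, that is, of all $Q\in A(\Omega)$ with $NQ=P$ for some $N\ge1$. The essential statement is the following.

\begin{proposition}\label{core}
Let $\eta$ be a scale, and let $P\in A(\CK)$ be thin with $h(P)=O(\eta)$. Then
$$\CK\cap\ol{F_0(P)}\ \subseteq\ \ol F\CC(\wt P).$$
\end{proposition}

Thus an algebraic function of $P$ can be rational over $\bK$ only if it is built from small functions, horizontal functions and isogenies.

\subsection{Key idea: radii of convergence}
Gao bounds the intersection of a section with the ramification divisor in two opposite ways. We keep this plan and change the quantity to be bounded. Let $x$ be an algebraic function of $P$. Expand it as a power series at $P$, and let $\rho(v)$ be minus the logarithm of its radius of meromorphy at the place $v$.

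On the one hand, if $x\in\CK$, differentiation along $B$ nearly preserves $v$-integrality. This forces the cover to be unramified along $x$ at most places, and gives $\sum_v\rho(v)=o(\eta)$ (\S\ref{step2}). On the other hand, Faltings heights are non-negative, and a slope inequality in the style of Bost \cite{Bos} bounds the height of the pointed cover by a multiple of $\sum_v\rho(v)$ (\S\ref{step3}). So the cover, translated by $-P$, is small. This is incompatible with a non-empty branch divisor when $P$ is generic enough.

\subsection{Three technical difficulties}\label{difficulties}
\head{Deep intersections}
A few places may carry a large part of $\sum_v\rho(v)$. At such places the reduction of $P$ is again thin. Hrushovski's theorem shows that it is generic unless it lies on a coset, and a Wronskian estimate disposes of cosets.

\head{Wild ramification}
When $A$ has a trace, the cover depends on horizontal parameters whose height is comparable to $\eta$. Their valuations need not be discrete, so Artin--Schreier extensions with defect could appear. The key lemma in \S\ref{keysection} excludes them.

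\head{Twists}
For curves, Samuel \cite{Sam} extracts $p$-th roots of a horizontal point until it is no longer horizontal. Here the horizontal part of $x$ is only defined over an extension of $\bK$, and after extracting roots its height is comparable to the genus of that extension. In \S\ref{twists} we show that such extensions cannot cancel each other in the absence of finite-field factors.

\subsection{Notations and terminology}
The \emph{locus} of a point over a field $E$ is the smallest closed $E$-subvariety containing it. The point is \emph{generic} over $E$ if its locus is the ambient variety. Stabilizers are taken for translations, and a \emph{coset} is a translate of an abelian subvariety. We write $E^\perf$ for the perfect closure of $E$. We use \cite{Con} for traces and the Lang--N\'eron theorem. Two further facts will be used often.

\begin{enumerate}[leftmargin=3em]
\item[(CW)] If $G$ is an abelian variety over $F_0$ and $Q\in G(\Omega)$, then $g(Q)=O(g(NQ))$ for every $N\geq 1$. This is the Chevalley--Weil theorem \cite[Chapter 10]{BG}, applied to the \'etale part of $[N]$.
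\item[(G)] Let $E\subseteq\Omega$ be algebraically closed and stable under $\Aut(\Omega/\bK(w))$, and let $x\in E(y)^\perf$. Then $x\in\FF_p(u,y)^\perf$ for a tuple $u$ in $E$ with $g(u)\le g(w,x,y)$. Indeed, let $u$ generate the field of definition of the locus of $(x,y)$ over $E$. It is fixed by $\Aut(\Omega/\bK(w,x,y))$.
\end{enumerate}

\section{Loci of limit points}
This section draws consequences from Hrushovski's theorem. The results of \S\ref{frob} are needed only for Theorem \ref{main}.

\subsection{Thin points}
Fix $t\in K\setminus K^p$. A \emph{$t$-field} is a field $E\supseteq\FF_p(t)$ with $E=\bigoplus_{i<p}t^iE^p$. It carries the derivation $\partial=d/dt$, whose kernel is $E^p$, and the Hasse derivatives $\partial_i$. Its field of constants $C_E=\bigcap_nE^{p^n}$ is algebraically closed if $E$ is separably closed. A separable algebraic extension of a $t$-field is a $t$-field. An extension $E\subseteq\Lambda$ of $t$-fields is separable, and $E$ is linearly disjoint from $\Lambda^{p^n}$ over $E^{p^n}$, hence from $C_\Lambda$ over $C_E$. Since $h(\partial u)=O(h(u)+1)$, the fields $K^\sep\subseteq F_0\subseteq F\subseteq\bK^\sep$ are separably closed $t$-fields. Their constants are $k$, $\bk$, $F\cap\CC$ and $\CC$.

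In this subsection $E\subseteq\Lambda$ are separably closed $t$-fields, and $A$ is an abelian variety over $E$. We call $A$ \emph{constant} if it is defined over $C_E$, and \emph{traceless} if no simple factor is isogenous to a constant one. By linear disjointness and specialization, a traceless variety stays traceless over $\Lambda$. Every $A$ is isogenous to a product $A^\tl\times A^\co$ of a traceless and a constant variety.

A point $P\in A(\Lambda)$ is \emph{thin over $E$} if $P\in A(E)+p^nA(\Lambda)$ for all $n$. It is \emph{free over $E$} if it is moreover generic over $EC_\Lambda$. As $E$ is algebraically closed in $\Lambda$, a point $Q\in A(\Lambda)$ is thin as soon as $pQ$ is. So a thin point has a \emph{tower}
$$Q_0=P,\qquad Q_n=\gamma_n+pQ_{n+1},\qquad \gamma_n\in A(E),\quad Q_n\in A(\Lambda).$$
Since $[p]$ factors through Frobenius, $E(Q_0,Q_1,\dots)$ is a $t$-field.

\begin{lemma}\label{thin}
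If $G$ is the product of an abelian variety over $K$ and an abelian variety over $\bk$, then every $P\in G(\bK)$ is thin over $F_0$.
\end{lemma}
\begin{proof}
Let $q=p^n$. If $G$ is defined over $K$, then $G(K)/qG(K)$ is finite by Lang--N\'eron. Now let $G$ be defined over $\bk$, and let $\iota\in J(K)$ be an Abel--Jacobi map of $B$. Up to a $\bk$-point, $P$ is a sequence of homomorphic images of $\iota$. The restrictions of these homomorphisms to $J[q]$ define a homomorphism $J[q]\to G[q]$ over $\bk$. The torsor $[q]^{-1}P$ is the push-out of $[q]^{-1}\iota$, so it is defined over $\bk K$. Since $H^1_{\rm fppf}(F_0,G)=0$, it becomes $[q]^{-1}\gamma$ for some $\gamma\in G(F_0)$. Then $P-\gamma\in qG(\bK^\sep)$.
\end{proof}

\begin{theorem}[Hrushovski \cite{Hru}]\label{hru}
Let $Y\subseteq A_\Lambda$ be a geometrically integral closed subvariety with finite stabilizer. If $Y(\Lambda)\cap\bigcap_np^nA(\Lambda)$ is Zariski dense in $Y$, then the abelian subvariety generated by $Y-Y$ is isogenous to one defined over $C_\Lambda$.
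\end{theorem}

This is the form in which \cite[Theorem 1.1]{Hru} is proved in characteristic $p$: the given subgroup is first replaced by $\bigcap_np^nA(\Lambda)$, with $\Lambda$ saturated; see also \cite{Bou}. Passing to a saturated extension is harmless, because traceless varieties stay traceless.

\begin{proposition}\label{ML}
Let $P\in A(\Lambda)$ be thin over $E$, and put $C=C_\Lambda$.
\begin{enumerate}[label=\normalfont(\arabic*),leftmargin=*]
\item Let $A=A^\tl\times A^\co$. If the locus of $P$ over $E$ has finite stabilizer, or if $P$ is algebraic over $EC$, then $P\in A(E)+A^\co(C)$.
\item The locus of $P$ over $\ol{EC}$ is a coset.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that the locus $Y$ over $E$ has finite stabilizer. The extension $\Lambda/E$ is regular. So the separable closure of the fraction field of $\Lambda\otimes_E\Lambda\otimes_E\cdots$ is a $t$-field containing independent copies $P_0,P_1,\dots$ of $P$. The points $P_i-P_0$ are infinitely $p$-divisible and dense in $Y-P_0$. By Theorem \ref{hru}, $Y-Y\subseteq A^\co$. We may therefore assume $A=A^\co$.

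We now argue with the Hilbert scheme, as in \cite{AV}. Choose $b_n\in A(E)$ with $P-b_n\in p^nA(\Lambda)\subseteq A(\Lambda^{p^n})$. Then $Y-b_n$ is defined over $E^{p^n}$. So the translation orbit of $Y$ in the Hilbert scheme is defined over every $E^{p^n}$, hence over $C_E$. Thus $Y=Y_0+a$ with $Y_0$ defined over $C_E$ and $a\in A(\ol E)$. If $N$ kills the stabilizer scheme of $Y_0$, then $N(a-b_n)\in A(E^{p^n})$ for all $n$. Therefore $N(P-a)\in A(C)$, so $P-a\in A(C)$ and $a\in A(\Lambda\cap\ol E)=A(E)$.

In general, let $T$ be a curve of genus $\ge2$ over $\ol\FF_p$, embedded in its Jacobian $J$. Choose $z\in T^r(C)$, generic over $C_E$, such that the locus of $P$ over $\ol{EC}$ is defined over $\ol{E(z)}$. The point $(P,z)$ of $A\times J^r$ is thin. Let $H$ be the reduced identity component of the stabilizer of its locus over $E$. This locus maps onto $T^r$, so $H\subseteq A$. By the first case, $P$ modulo $H$ is algebraic over $EC$. Hence the locus of $P$ over $\ol{EC}$ is $P+H$. If $P$ is algebraic over $EC$, then $H=0$, and the first case applies to $(P,z)$ itself.
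\end{proof}

\begin{lemma}\label{reduction}
Let $P$ be free over $E$, with tower $(Q_n)$. Let $w$ be a valuation, trivial on $E$, of a field containing $E(Q_0,Q_1,\dots)$, and suppose that its residue field is a $t$-field. Then either the reduction $\ol P$ is free over $E$, or there is an abelian subvariety $H\subsetneq A$ such that $A/H$ is simple and traceless and $\ol P$ maps to an $E$-point of $A/H$.
\end{lemma}
\begin{proof}
Reducing the tower shows that $\ol P$ is thin. Suppose that neither alternative holds. By Proposition \ref{ML}, there are a surjection $\pi\colon A\to A'\ne0$ with $A'$ constant and a point $a\in A'(E)$ such that $\pi\ol P-a$ is infinitely $p$-divisible over the separable closure of the residue field. Write $P=b_n+p^nQ_n$ with $b_n\in A(E)$. Then $\pi b_n-a$ is divisible by $p^n$ over a regular extension of $E$, hence over $E$. So $\pi P-a\in\bigcap_np^nA'(\Lambda)\subseteq A'(C_\Lambda)$, and $P$ is not free.
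\end{proof}

\subsection{Germs of covers}\label{germs}
A \emph{cover} of a variety $W$ is its normalization in a finite separable extension of its function field. A \emph{pointed cover} of $(W,o)$, where $o$ is a smooth point, is a cover with a point over $o$ at which it is \'etale.

Suppose that $W$ is a subvariety of $G_\Omega$, where $G$ and $o$ are defined over an algebraically closed field $k_1\subseteq\Omega$. Then $W$ together with a pointed cover has a smallest algebraically closed field of definition $\ol{k_1(\mu)}$ over $k_1$, where $\mu$ is a finite tuple fixed by all elements of $\Aut(\Omega/k_1)$ which preserve these data. To see this, take local coordinates $\bs$ of $W$ at $o$ defined over $k_1$. The function field $\CR$ of the cover becomes a subfield of $\Frac\,\Omega[[\bs]]$. Its elements which are integral over $\Omega[\bs]$, with poles of order at most $n$ at infinity, form a finite-dimensional space of power series. This space generates $\CR$ for large $n$. Let $\mu$ generate the field of definition of $W$ and of the reduced echelon basis of this space.

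By pointing at a general $\bk$-point, we deduce that a cover of a $\bk$-variety which is defined over two algebraically closed fields containing $\bk$ is defined over their intersection. Also, by Galois theory, a subcover of a cover defined over an algebraically closed field is defined over that field.

Let $G$ be an abelian variety over an algebraically closed field $E\subseteq\Omega$. Let $Q\in G(\Omega)$ have locus $W$ over $E$, and let $y$ be algebraic over $E(Q)$. The separable closure of $E(Q)$ in $E(Q,y)$ defines a cover of $W$ with a tautological point over $Q$. Translating by $-Q$, we get a pointed cover of $(W-Q,0)$. We call it the \emph{germ} of $(Q,y)$ over $E$.

\begin{lemma}\label{horizontal}
Let $E$ be the algebraic closure of a $t$-field between $F_0$ and $\bK^\sep$, and let $G$ be defined over $\bk$. If $Q\in G(E)+G(\CC)$ and $y$ lies in $E\CC$, then the germ of $(Q,y)$ over $E$ is horizontal. In particular, $W-Q$ is horizontal.
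\end{lemma}
\begin{proof}
We may assume $Q\in G(\CC)$. The fields $E$ and $\CC$ are linearly disjoint over the algebraically closed field $C_0=E\cap\CC$. So $W$ is defined over $C_0$, and $y$ lies in $E\cdot\ol{C_0(Q)}$. By Galois theory the cover has function field $E\cdot C_0(Q,y_0)$ with $y_0$ in $\ol{C_0(Q)}\subseteq\CC$. The germ is that of $(Q,y_0)$ over $C_0$.
\end{proof}

\subsection{Frobenius twists}\label{frob}
For $m\in{}^*\NN$, the map $\sigma^m\colon u\mapsto u^{p^m}$ is an isomorphism of $\Omega$ onto a subfield $\Omega_m$. It multiplies heights by $p^m$, commutes with $\Aut(\Omega/\bK)$, and restricts to an automorphism of $\bk$. If $m$ is infinite, then $\Omega_m\subseteq\CC$. For a variety $G$ over $\bk$, put $G_m=\sigma^{-m}G$.

Suppose that a horizontal object has smallest algebraically closed field of definition $\ol{\bk(\mu)}\ne\bk$. There is a largest $m$ with $\mu$ in $\sigma^m\bK^\sep$, which we call a \emph{depth} of the object. Then $m$ is infinite, the object is defined over $\Omega_m$, and its image under $\sigma^{-m}$ is not horizontal.

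We call an abelian variety \emph{admissible} if it is the product of a traceless variety defined over $K$ and of varieties $(A_i)_{m_i}$, where each $A_i$ is defined over $k$ and has no finite-field factor.

\begin{lemma}\label{rigid}
Let $A,A'$ be abelian varieties over $k$, where $A$ has no finite-field factor, and let $m-m'$ be positive and infinite. Then $A_m$ and $A'_{m'}$ have no common isogeny factor. For infinite $m$, every point of $A_m(\bK)$ of finite height lies in $A_m(\bk)$.
\end{lemma}
\begin{proof}
We may assume that $m'=0$ and that $A,A'$ are simple. Following an idea of Oort \cite{Oor}, we fix the $p$-divisible group: by Dieudonn\'e--Manin, we may change $A$ by an isogeny so that $A[p^\infty]$ is a group $\mathbb X$ defined over $\FF_p$. If the claim fails, there are isogenies $A'\to A_n$ of one fixed degree $N$ for infinitely many $n\in\NN$. The $p$-part of the kernel is determined by an element of the finite group $\Hom(A'[p^\infty],\mathbb X)/N$. So there are finitely many kernels, and $A\cong A_j$ for some integer $j\ge1$. Up to automorphisms, $A$ has finitely many polarizations of a given degree \cite{NN}. So the moduli point of a polarization of $A$ is periodic under Frobenius, and $A$ is defined over $\ol\FF_p$, a contradiction. For the last assertion, take $A'$ to be the Jacobian of $B$.
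\end{proof}

\begin{lemma}\label{centre}
Let $G$ be an abelian variety over $\bk$ and let $P\in G(\bK)$. Let $E\supseteq\bk$ be an algebraically closed subfield of $\Omega$ stable under $\Aut(\Omega/\bK)$. Let $D\subseteq G_E$ be a closed subset with finite stabilizer such that $D-P$ is defined over $\Omega_m$. Then there are $a\in G(E)$, $N\ge1$ and $Q_0\in G_m(\bK)$ such that $D-a$ and $P-a$ are defined over $\Omega_m$, and
$$N(P-a)-\sigma^mQ_0\in G(E\cap\Omega_m).$$
\end{lemma}
\begin{proof}
The translation orbit of $D$ is defined over $E$ and over $\Omega_m$. So it contains a member $D-a$ defined over $E\cap\Omega_m$. As the stabilizer is finite, $a\in G(E)$ and $P-a\in G(\Omega_m)$. The conjugates of $P-a$ over $\bK$ differ from it by points of $G(E\cap\Omega_m)$. Take for $N$ and $Q_0$ the degree and the trace of $\sigma^{-m}(P-a)$ over $\bK$.
\end{proof}

\begin{proposition}\label{coset}
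Let $G$ be admissible and let $P\in G(\bK)$ have height $O(\eta)$. Then the locus of $P$ over $\ol F_\eta$ is a coset.
\end{proposition}
\begin{proof}
Divide by the reduced identity component of the stabilizer. By Proposition \ref{ML}(1), the traceless component of $P$ becomes small. After an isogeny, we may thus assume that $G$ is admissible and defined over $\bk$, and that the locus $Y$ has finite stabilizer. We must show that $P$ is small.

Suppose not. Then $Y-P$ is not defined over $\bk$. It is horizontal by Proposition \ref{ML}(1) and Lemma \ref{horizontal}. Let $m$ be a depth, put $\omega=\eta/p^m$, and apply Lemma \ref{centre} with $D=Y$ and $E=\ol F_\eta$. If $\omega$ is finite, then $Q_0\in G_m(\bk)$ by Lemma \ref{rigid}, so $P$ is small. Hence $\omega$ is a scale. The point $Q=\sigma^{-m}(P-a)$ has locus $Y'=\sigma^{-m}(Y-a)$ over $\ol F_\omega$, and $NQ-Q_0\in G_m(\ol F_\omega)$. So the locus of $Q_0$ has finite stabilizer. By Proposition \ref{ML}(1), $Q_0$ lies in $G_m(\ol F_\omega)+G_m(\CC)$, and hence so does $Q$. Then $Y'-Q=\sigma^{-m}(Y-P)$ is horizontal, contrary to the choice of $m$.
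\end{proof}

\begin{lemma}\label{deeppart}
Let $A=A^\tl\times A^\co$ be defined over $K$, with $A^\co$ defined over $k$ and without finite-field factors. Let $P\in A(\bK)$ and let $m$ be infinite. Then
$$\ol{F_0(P)}\cap\Omega_m=\ol{\bk(\sigma^mR)}$$
for some $R\in A'_m(\bK)$, where $A'$ is defined over $k$ and has no finite-field factor.
\end{lemma}
\begin{proof}
First let $G$ be admissible and $R\in G(\bK)$. Proposition \ref{ML} gives a quotient $G'$ of $G^\co$ by an abelian subvariety, with projection $\pi\colon G\to G'$, such that $\pi R=a+c$ with $a\in G'(F_0)$ and $c\in G'(\CC)$, and such that $R$ is algebraically independent of $F_0\CC$ over $F_0(c)$. Multiplying $\pi$ by an integer and taking traces, we may assume $a,c\in G'(\bK)$. As $F_0$ and $\CC$ are linearly disjoint over $\bk$,
\begin{equation}\label{constants}
\ol{F_0(R)}\cap\CC=\ol{\bk(c)}.
\end{equation}
If $G=A'_j$ with $j$ infinite, then $a\in G'(\bk)$ by Lemma \ref{rigid}. In that case $\dim G'<\dim G$ unless $R$ is horizontal.

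By \eqref{constants} for $P$, there is a horizontal $c\in A'(\bK)$, with $A'$ as in the statement, such that $\ol{F_0(P)}\cap\Omega_m\subseteq\ol{\bk(c)}\subseteq\ol{F_0(P)}$. Choose it with $\dim A'$ minimal. Write $c=\sigma^jR$ with $R\in A'_j(\bK)$ and $j\le m$ maximal; then $j$ is infinite. If $m-j$ were infinite, $R$ would not be horizontal, and \eqref{constants} for $R$ would contradict minimality. So $m-j$ is finite, and $\sigma^{-m}(p^{m-j}c)$ is the required point.
\end{proof}

\section{Algebraic functions of limit points}
In this section we prove Proposition \ref{core}. We establish two height estimates in \S\ref{prelim} and the key lemma in \S\ref{keysection}. The proof itself occupies the three remaining subsections. The scale $\eta$ is fixed.

\subsection{Preliminaries on heights}\label{prelim}
Consider the valuations of $\ol K$ which extend a normalized valuation of $K/k$. Give this set the Galois-invariant measure for which the fibre over each point of $B$ has mass $1$. Then $\int v(u)=0$ and $h(u)=\int(-v(u))^+$ for $u\ne0$. A \emph{place} is an element of the ultrapower of this set. It defines a valuation of $\Omega$, and each value has a finite denominator. Our functions on places are always given by sequences of locally constant, compactly supported functions, so they have integrals in ${}^*\mathbb R$. A function is \emph{negligible} if the integral of its absolute value is $o(\eta)$. For a closed subscheme $W$ of a projective variety over $F$, we write $\lambda_W(P,v)$ for the non-negative Weil function attached to a system of equations. It has the usual functorial properties up to negligible functions.

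Let $\bK'\subseteq\CK$ be a finite separable extension of $\bK$. Put $\delta(v)=0$ if $t-t(v)$ is a uniformizer of $\bK'$ at $v$. Otherwise let $\delta(v)$ be one plus the valuation of the different of the map $t$. By Hurwitz's formula, $\delta$ is negligible. The chain rule gives constants $c_i\in\NN$ such that, for $u\in\bK'$,
\begin{equation}\label{derivative}
v(\partial_iu)\ge v(u)-c_i(1+\delta(v)),\qquad\text{and}\qquad v(\partial_iu)\ge-c_i\delta(v)\ \text{ if }v(u)\ge0.
\end{equation}

In the next two lemmas, $G$ is an abelian variety over $F_0$ with a symmetric very ample line bundle $L$, and $P\in G(\CK\cap\bK^\sep)$ has height $O(\eta)$. The first is an analogue of Yamanoi's estimate in codimension two \cite{Yam}; compare also \cite{Gao2}.

\begin{lemma}\label{gcd}
Suppose that $P$ is thin over $F_0$ and generic over $F$. If $W\subseteq G_F$ has codimension at least $2$, then $\min\{1,\lambda_W(P,\cdot)\}$ is negligible.
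\end{lemma}
\begin{proof}
Let $d=\dim G$. Choose $c$ with $h^0(W,L^m\otimes\alpha)\le cm^{d-2}$ for all $m\ge1$ and all $\alpha\in{\rm Pic}^0(G_{\ol F})$. The same bound holds for translates of $W$. Let $q=p^n$, and write $P=\gamma+qQ$ with $\gamma\in G(F_0)$ and $Q\in G(\bK^\sep)$. Factor $[q]$ as $G\to G^{(q)}\xrightarrow{V}G$, and put $W'=V^{-1}(W-\gamma)$.

The line bundle $V^*L$ is algebraically equivalent to $(L^{(q)})^q$. Over $\ol F$, the homogeneous bundle $V_*\mathcal O$ is an iterated extension of $q^d$ elements of ${\rm Pic}^0$ \cite{Muk}. Therefore
$$h^0\big(W',(L^{(q)})^{mq}\big)\le cq^dm^{d-2}.$$
The map $s\mapsto s^{(q)}|_{W'}$ on $H^0(G_F,L^{mq})$ is semilinear for the $q$-th power map of $F$, and $[F:F^q]=q$. Its source has dimension at least $(mq)^d$. So it kills some $s\ne0$ when $m=\lfloor\sqrt{cq}\rfloor+1$. This section vanishes on the set $[q]^{-1}(W-\gamma)$, and $s(Q)\ne0$ by genericity.

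By (CW), $Q\in G(\CK)$. So outside a set of places of measure $o(\eta)$, the coordinates of $Q$ have integral valuations, and $\lambda_W(P,v)>0$ implies $\lambda_{{\rm div}(s)}(Q,v)\ge1$. Hence
$$\int\min\{1,\lambda_W(P,v)\}\le mq\,h_L(Q)+o(\eta)\le\frac{2m}{q}h_L(P)+o(\eta).$$
Finally, $m/q\to0$ as $n\to\infty$.
\end{proof}

The second lemma combines Siegel's use of isogenies with the Wronskian of Steinmetz \cite{Ste}.

\begin{lemma}\label{deep}
Suppose that $G\ne0$ and that $P$ is generic over $F\CC$. For every real $\varepsilon>0$ there is $l\in\NN$ with $\int(\lambda_0(P,v)-l)^+\le\varepsilon\eta$.
\end{lemma}
\begin{proof}
Let $N$ be prime to $p$ and let $NQ=P$, so that $Q\in G(\CK\cap\bK^\sep)$. Let $u$ be a non-constant quotient of two sections of $L$, regular at the points $\zeta\in G[N]$. Put $y=u(Q)$ and $b_\zeta=u(\zeta)\in F_0$. Then $h(y)\le N^{-2}h_L(P)+o(\eta)$, and $\lambda_0(P,v)\le\max_\zeta v(y-b_\zeta)^+$ up to a negligible function.

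Let $U_j$ be the $\bk$-span of the monomials of degree at most $j$ in the $b_\zeta$. Its dimension grows at most polynomially, so we can fix $j$ with $\dim U_{j+1}\le2\dim U_j$. Let $f_1,\dots,f_n$ be a basis of $U_{j+1}\oplus yU_j$. Since $y\notin F\CC$, it is linearly independent over $\CC$. So some Wronskian $\Delta=\det(\partial_{i_a}f_b)$ is non-zero. We take the orders $i_a$ lexicographically minimal; then multiplying all the $f_b$ by $z$ multiplies $\Delta$ by $z^n$ \cite[\S1]{SV}.

Let $l=\max_ac_{i_a}$. Where $v(y)<0$, divide all the $f_b$ by $y$. Elsewhere, replace $y$ by $y-b_\zeta$, which does not change $\Delta$. By \eqref{derivative}, up to a negligible function,
$$v(\Delta)\ge\dim U_j\cdot\max_\zeta\,(v(y-b_\zeta)-l)^+-n\,(-v(y))^+.$$
As $\int v(\Delta)=0$ and $n\le3\dim U_j$, we get $\int(\lambda_0(P,v)-l)^+\le3N^{-2}h_L(P)+o(\eta)$. Take $N$ large.
\end{proof}

\subsection{A key lemma}\label{keysection}
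The following lemma provides normal forms for Artin--Schreier equations. Normal forms of this kind are the basis of Epp's elimination of wild ramification \cite{Epp}. The difficulty here is that $\kappa$ is not separably algebraic over a finitely generated extension of $C$.

\begin{lemma}\label{key}
Let $C$ be algebraically closed and let $E=C(t)^\sep$. Let $P\in A(\Lambda)$ be free over $E$, with tower $(Q_n)$, and let $\kappa$ be the separable closure of $\kappa_\infty=E(Q_0,Q_1,\dots)$. For any $u_1,\dots,u_r\in\kappa$ there are finitely many $e_j\in\kappa$, linearly independent over $C$ modulo $\kappa^p$, such that every $u_i$ is a $C$-linear combination of $1$ and the elements $e_j^{p^n}$, $n\geq0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{For every prime divisor $D$ of $A$, the valuation ${\rm ord}_D$ of $E(P)$ has a discrete extension to $\kappa_\infty$ with perfect residue field.}

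Let $\nu$ be any extension. Its value group lies in $\ZZ[1/p]$, and its ring $O_\nu$ is the union of the local rings of prime divisors of $A$ at the successive levels of the tower. Since $[p]$ factors through Frobenius, $O_\nu=\sum_{i<p}t^iO_\nu^p$. In particular $\partial O_\nu\subseteq O_\nu$, and the residue field $\mathfrak r$ is either perfect or a $t$-field.

Suppose that $\mathfrak r$ is perfect, and choose $b\in O_\nu$ with $\nu(t-b^p)>0$. If $\nu$ were not discrete, its value group would be $p$-divisible. Then $t-b^p=uy^p$ with $u$ a unit and $\nu(y)>0$, and $1=y^p\partial u$, which is absurd. So $\nu$ is as required.

Suppose that $\mathfrak r$ is a $t$-field. The reduction of $P$ is the generic point of $D$. By Lemma \ref{reduction}, $D$ is a fibre of a quotient $\pi\colon A\to A'=A/H$, where $A'$ is an elliptic curve with $j(A')\notin C$. The reduction $a_n$ of $\pi Q_n$ is algebraic over $E$, so it lies in $A'(E)$. The curve $A'$ is ordinary. If a point $\zeta$ of order $p^n$ is rational over $E$, then $A'\cong(A'/\langle\zeta\rangle)^{(p^n)}$ and $j(A')\in E^{p^n}$. So for large $n$ the point $\zeta$ is inseparable over $E$. Then $\pi^{-1}(a_n+\zeta)$ defines a prime divisor of level $n$ above $D$ whose function field contains $t^{1/p}$. Any extension of its valuation falls under the previous case.

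\medskip\noindent
\textbf{Step 2.} \emph{Let $\kappa'=\kappa_\infty(u_1,\dots,u_r)$. Every $u\in\kappa'\setminus E$ has a pole at a discrete valuation of $\kappa'/E$ with perfect residue field.}

For large $n$, the field $E(Q_n,u_1,\dots,u_r)$ contains $u$ and is linearly disjoint from $\kappa_\infty$ over $E(Q_n)$. On the corresponding cover of $A$, choose a polar prime divisor of $u$, and let $D$ be its image. Apply Step 1 to $D$ and to the free point $Q_n$. By linear disjointness, the two valuations have a common extension to $\kappa'$, and $\kappa'/\kappa_\infty$ is finite.

\medskip\noindent
\textbf{Step 3.} Let $C[\phi]$ be the twisted polynomial ring with $\phi c=c^p\phi$. It is a left and right principal ideal domain, and $\kappa/C$ is a torsion-free module over it via $\phi u=u^p$. Let $U$ be the submodule generated by the $u_i$, and put
$$U'=\{u\in\kappa/C:\ \phi^nu\in U\text{ for some }n\}.$$
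This is a submodule of finite rank. It lies in $\kappa'/C$, because $\kappa'$ is a $t$-field. We claim that it is finitely generated.

For a perfect field $\mathfrak r\supseteq C$, the module of principal parts $\mathfrak r((z))/\mathfrak r[[z]]=\bigoplus_{p\nmid j}\mathfrak r[\phi]z^{-j}$ is free over $C[\phi]$. By Step 2, linear maps to free modules separate the points of the image of $U'$ in $\kappa/E$. As the rank is finite, finitely many of these maps embed this image in a free module. So the image is finitely generated. Next, $U\cap(E/C)$ is finitely generated, so $U'\cap(E/C)$ lies in $E_1/C$ for a finite separable extension $E_1$ of $C(t)$. Principal parts embed $E_1/C$ in a free module too. This proves the claim.

Thus $U'$ is free of finite rank. Let the $e_j$ lift a basis. If $\sum c_je_j=u^p$ with $c_j\in C$ and $u\in\kappa$, then $u\in U'$. So $\sum c_je_j\in\phi U'$, and all the $c_j$ vanish.
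\end{proof}

\subsection{Step 1: reductions}
Let $P$ be as in Proposition \ref{core}, and let $x\in\CK\cap\ol{F_0(P)}$. By Proposition \ref{ML} over $F$, an isogeny transforms $P$ into $(P_1,a+c)$, where $P_1$ is free over $F$, the point $a$ is defined over $F$, and $c$ is horizontal. Since $c$ is divisible, $a$ is thin over $F_0$. Apply Proposition \ref{ML} to $a$ over $F_0$. We find that $x$ is algebraic over $F_0(P_1,P_2,P_3)$, where the $P_i\in A_i(\CK)$ are thin points of height $O(\eta)$ and
\begin{itemize}
\item $P_1$ is free over $F$, and is a homomorphic image of $P$;
\item $P_2$ is defined over $F$ and is free over $F_0$;
\item $P_3$ is horizontal.
\end{itemize}
Spread $A_1\times A_2$ out to an abelian scheme $\CV$ over a smooth $\bk$-curve whose function field lies between $\bk K$ and $F_0$. Then $(P_1,P_2)$ is a point $\xi$ of the smooth $\bk$-variety $\CV$, and $\xi$ is generic over $\CC$. The field $\ol F\CC(\wt P)$ is perfect, because $[p]$ factors through Frobenius. So we may replace $x$ by some $x^{p^n}$, and assume that $x$ is separable over $\bk(P_3,\xi)$.

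An \emph{arc} is a point $\xi(s)\in\CV(\Omega[[s]])$ with $\xi(0)=\xi$ of one of the following two kinds:
\begin{enumerate}[label=(\alph*)]
\item $\xi(s)=\xi+\theta(s)$, where $\theta(s)\in A_1(F[[s]])$ is algebraic over $F(s)$;
\item if $A_1=0$, a point $\xi(s)\in\CV(F[[s]])$ which is algebraic over $F(s)$.
\end{enumerate}
An arc defines a $\CC$-embedding $\CC(\xi)\to\Omega[[s]]$. It extends uniquely to $\CC(\xi,x)$ so that the image $x(s)$ of $x$ satisfies $x(0)=x$.

Let $y\in\ol K[[s]]$ be algebraic, let $v$ be a valuation of $\ol K$ as in \S\ref{prelim}, and let $\pi\in K$ satisfy $v(\pi)=1$. Define $\rho_y(v)$ as the least integer $r\ge0$ such that $y(\pi^rs)$ is a quotient of two power series with $v$-integral coefficients in a finite extension of $K$. An algebraic series $y\in\Omega[[s]]$ is a sequence of algebraic series of bounded degree, so it gives a function $\rho_y$ on places.

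We recall Eisenstein's bound. The series $y-y(0)$ is a coordinate of the solution without constant term of a polynomial system $\bu=\Psi(s,\bu)$, with $\Psi$ in the ideal $(s)+(\bu)^2$. If the coefficients of $\Psi$ have valuation at least $-r$, where $r\ge0$, then rescaling $\bu$ and $s$ by elements of valuations $r$ and $2r$ makes the system integral. Hence
\begin{equation}\label{eisenstein}
\rho_y(v)\le\lceil2r\rceil.
\end{equation}
In particular, $\rho_y$ is negligible if $y\in F[[s]]$.

\subsection{Step 2: lower bound for the radii}\label{step2}
\begin{proposition}\label{radius}
For every arc, the function $\rho=\rho_{x(s)}$ is negligible.
\end{proposition}

Suppose on the contrary that $\int\rho\ge\varepsilon\eta$ for a real number $\varepsilon>0$.

\head{Choice of a place}
Let $(Q_n)$ be a tower for $(P_1,P_2)$ over $F_0$. Choose a countable algebraically closed field $k_0\subseteq\bk$ over which $\CV$, $A_3$ and $t$ are defined, such that the points $\gamma_n$ of the tower are defined over $E_0=k_0(t)^\sep$ and $x$ is separable over $k_0(P_3,\xi)$. Choose a countable separably closed $t$-field $F'\subseteq F$ containing $E_0$ and $P_2$. We take it large enough that the series $\theta(s)$ in case (a), or $\xi(s)$ in case (b), is defined over $F'$, and that the locus of $P_3$ over $C_F$ is defined over $C_{F'}$. Put
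$$C=\ol{C_{F'}(P_3)},\qquad M=CE_0(Q_0,Q_1,\dots),\qquad L=F'M(x).$$
Then $M$ and $L$ are countable $t$-fields. Their elements have height $O(\eta)$, and lie in $\CK$ by (CW). Choose a point $z$ on a power $\mathcal E^r$ of an elliptic curve over $\ol\FF_p$, generic over $C_{F'}$, with $C=\ol{C_{F'}(z)}$. The point $(P_1,z)$ is thin, and generic over $F$.

Let $\psi_1,\psi_2,\dots$ be non-negative functions with $\int\psi_j\le2^{-j-1}\varepsilon\eta$. For every $n$ there is a place with $\rho>\psi_1+\dots+\psi_n$. By countable saturation of the ultrapower, there is one place with $\rho>\psi_j$ for all $j$. Apply this to suitable multiples of the functions of \S\ref{prelim}, using Lemmas \ref{gcd} and \ref{deep}. We obtain a place $v$ with $\rho(v)\ge1$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item $v(u)=O(\rho(v))$ for $u\in L^\times$, and $v(u)=o(\rho(v))$ for $u\in F'^\times$. Also $\delta(v)=o(\rho(v))$ for each finite extension of $\bK$ generated by elements of $L$.
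\item $\min\{1,\lambda_W((P_1,z),v)\}=o(\rho(v))$ for each $W\subseteq(A_1\times\mathcal E^r)_{F'}$ of codimension at least $2$.
\item For each quotient $\pi\colon A_1\to A_1/H\neq0$ by an abelian subvariety, each $a\in(A_1/H)(F')$ and each $N\ge1$, there is $l\in\NN$ with $\lambda_0(\pi P_1-a,v)\le l+\rho(v)/N$.
\end{enumerate}
Let $O$ be the valuation ring of all $u\in\Omega$ with $(-v(u))^+=o(\rho(v))$. It contains $F'$, so $\xi\in\CV(O)$. On $L$ it is the ring of a real valuation $w$, the standard part of $v/\rho(v)$. We shall prove:
\begin{enumerate}[label=(\Alph*)]
\item $O_0=O\cap C(\xi)$ is a local ring of the scheme $\CV\times_{k_0}{\rm Spec}(O\cap C)$;
\item $M(x)/M$ is unramified at $w$.
\end{enumerate}

These assertions lead to a contradiction. Indeed, $M$ is obtained from $C(\xi)$ by adjoining $E_0$ and pulling back by isogenies over $E_0\subseteq O$. So $M$ is purely inseparable over an unramified extension of $C(\xi)$. By (B) and separability, $x$ or $1/x$ lies in the strict henselization of $O_0$ in $O$. Let $O\{s\}\subseteq O[[s]]$ be the henselization of $O[s]$ along $(s)$. The arc is a point of $\CV(O\{s\})$, so by (A) it maps $O_0$ into $O\{s\}$. By Hensel's lemma, $x(s)$ or $1/x(s)$ lies in $O\{s\}$. It is therefore given by a system $\bu=\Psi(s,\bu)$ with coefficients in $O$. Now \eqref{eisenstein} gives $\rho(v)\le\lceil2r\rceil$, where $r=o(\rho(v))$ has a finite denominator. This is impossible, since $\rho(v)\ge1$.

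\head{The case where $\rho(v)$ is finite}
By (i), $\delta(v)=0$ for every finite extension generated by elements of $L$. So $v$ takes values in $\ZZ$ on $L^\times$, it is proportional to $w$, and $v(\partial u)\ge v(u)-1$. It is trivial on $F'$ and on the perfect field $C$.

By (ii), the reduction of $(P_1,z)$ has transcendence degree at least $\dim A_1+r-1$ over $F'$. The field $F'$ contains $(t,P_2)$, which has transcendence degree $1+\dim A_2$ over $C_{F'}$. So the reduction of $\xi$ has transcendence degree at least $\dim\CV-1$ over $C$. The local ring of $\CV_C$ at this point is a field or a discrete valuation ring, and it is dominated by $O_0$. This proves (A).

Assertion (B) is clear if $v$ is trivial on $M$. Otherwise $M/M^p$ has degree $p$ and ramification index $p$, so the residue field of $M$ is perfect. Choose $b\in M$ with $v(t-b^p)>0$. Since $\partial(t-b^p)=1$, we have $v(t-b^p)=1$. So $M(x)/M$ has ramification index $1$ and separable residue extension. This proves (B).

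\head{The case where $\rho(v)$ is infinite}
By (i) and \eqref{derivative}, $w(\partial u)\ge w(u)$ on $L$. It follows that $O\cap L=\bigoplus_{i<p}t^i(O\cap L)^p$ and that $\partial$ acts on the residue field $\ol L$. So $\ol L$ is a $t$-field. By Lemma \ref{reduction} and (iii), the reduction of $P_1$ is free over $F'$. The point $P_2\in A_2(F')$ is free over $E_0$. Hence the reduction of $\xi$ is generic over the constants of $\ol L$, which contain the residue field of $C$. The local ring of $\CV\times_{k_0}{\rm Spec}(O\cap C)$ at the generic point of its special fibre is a valuation ring, and it is dominated by $O_0$. This proves (A).

For (B), choose a subfield $C_1\subseteq O\cap C$, containing $k_0$, which maps onto the residue field of $C$. By (A), $O$ contains the separable closure $\kappa$ of $C_1E_0(Q_0,Q_1,\dots)$. Let $M^\ur\subseteq L^\ur$ be the maximal unramified extensions in $\Omega$ with respect to $O$, that is, the fraction fields of the strict henselizations. The derivation $\partial$ preserves the valuation ring of $L^\ur$ and its maximal ideal.

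Every non-zero element of $\kappa\otimes_{C_1}C$ has the form $uc(1-y)$ with $u\in\kappa$, $c\in C$, and $y\in\kappa\otimes_{C_1}C$ of positive valuation. Therefore $\kappa C=\kappa M$ has residue field $\kappa$ and divisible value group, and $M^\ur$ is its henselization. As the valuation is real, $\kappa\otimes_{C_1}C$ is dense in $M^\ur$. The absolute Galois group of $M^\ur$ is a pro-$p$ group.

If (B) fails, $M^\ur(x)$ therefore contains some $y\notin M^\ur$ with $a=y^p-y\in M^\ur$. We may change $a$ by any element $b^p-b$ with $b\in M^\ur$. These include all elements of non-negative valuation and all elements of $C$. So we may assume $a\in\kappa\otimes_{C_1}C$, and we may replace a term $e^pc$ by $ec^{1/p}$. Apply Lemma \ref{key} to $(P_1,P_2)$, which is free over $C_1(t)^\sep$. We may then assume
$$a=\sum_je_jc_j,\qquad c_j\in C,$$
with $e_j\in\kappa$ linearly independent over $C_1$ modulo $\kappa^p$. Let $c$ be a coefficient $c_j$ of minimal valuation. As $y\notin M^\ur$, we have $w(c)<0$. Modulo the maximal ideal, $a/c$ is congruent to a non-zero $C_1$-linear combination $e$ of the $e_j$. Hence $w(y)=w(c)/p$ and $(y/c^{1/p})^p\equiv e$. Applying $\partial$ gives $w(\partial e)>0$. But $e\notin\kappa^p$, so $\partial e\in\kappa^\times$ is a unit. This proves (B), and with it Proposition \ref{radius}. \qed

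\subsection{Step 3: upper bound for the height of the cover}\label{step3}
\begin{lemma}\label{slope}
Let $y_1,\dots,y_r\in\Omega[[s]]$ be algebraic, with all $\rho_{y_i}$ negligible. Suppose that $\Omega(s,y_1,\dots,y_r)$ is the function field of a non-hyperelliptic curve $Y$ of genus $\gamma\ge3$. Then this field is generated over $\Omega$ by elements of $\ol F((s))$.
\end{lemma}
\begin{proof}
Put $\rho=\max_i\rho_{y_i}$. Write regular differentials on $Y$ as $\sum a_is^i\,ds$. For $N\ge2\gamma-1$, the first $N$ coefficients embed $H^0(Y,\Omega^1_Y)$ as a subspace $V_N\subseteq\Omega^N$. We claim that its Pl\"ucker point satisfies
\begin{equation}\label{plucker}
h(V_N)\le\gamma N\int\rho.
\end{equation}
It suffices to check this for each term of the sequence defining $Y$. So let $Y$ be a smooth curve over a finite extension $K'$ of $K$. Enlarge $K'$ so that the Jacobian $J$ is semistable and so that $K'(Y)\subseteq\Frac\,R$ for every $v$. Here $R=O_v[[s']]$, where $O_v\subseteq K'$ is the valuation ring and $s=\pi^{\rho(v)}s'$. Let $\varpi$ be a uniformizer of $O_v$.

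The Abel--Jacobi map gives a point of $J(\Frac\,R)$. It extends over the Dedekind ring $R[1/\varpi]$, since $J$ is proper. It also extends to an $R_{(\varpi)}$-point of the N\'eron model, since $O_v\to R_{(\varpi)}$ has ramification index $1$ and separable residue extension \cite[\S7.2, Theorem 1]{BLR}. So for an invariant differential $\alpha$ on the N\'eron model,
$$\alpha/ds'\in R[1/\varpi]\cap R_{(\varpi)}=R.$$
That is, $v(a_i)\ge-(i+1)\rho(v)$. Taking exterior powers and summing over $v$, we get $h(V_N)+h_{\rm Fal}(J)\le\gamma N\int\rho$. Here $h_{\rm Fal}(J)$ is the normalized degree of the Hodge bundle, which is non-negative in every characteristic \cite[Chapters IX and XI]{MB}. This proves \eqref{plucker}.

Thus every $V_N$ is small, and the reduced echelon basis of $H^0(Y,\Omega^1_Y)$ has coefficients in $\ol F$. The ratios of its elements generate the function field, since the canonical map is an embedding.
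\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $(W,o)$ be $(A_1,0)$ in case (a), and $(\CV_F,\xi)$ in case (b). Choose local coordinates $\bs=(s_1,\dots,s_d)$ at $o$ defined over $F$. Moving $\xi$ along $W$ turns $x$ into an algebraic series $x(\bs)$. Choose $y(s)\in k[[s]]$ such that $k(s,y(s))$ is the function field of a non-hyperelliptic curve of genus $3$. Consider the pointed cover of $(W,o)$ with function field
$$\CR=\Omega(W)\big(x(\bs),y(s_1)\big)\subseteq\Frac\,\Omega[[\bs]].$$
We claim that it is small.

Let $\alpha\in\Aut(\Omega/\ol F)$ act on coefficients. Choose $\lambda\in\bk^d$ generic over a countable algebraically closed field $\Omega_0$ over which $\CR$ and $\alpha\CR$ are defined. Substituting $\bs=\lambda s$ in their generators gives subfields $\CR_\lambda$ and $\alpha\CR_\lambda$ of $\Omega((s))$. This substitution preserves the degrees of $\CR$ and of $\CR\cdot\alpha\CR$. Indeed, $\Omega_0(\lambda,s)$ is purely transcendental over $\Omega_0(\bs)$, and $\Omega_0(\lambda)((s))$ is linearly disjoint from $\Omega$ over $\Omega_0(\lambda)$. The line $\bs=\lambda s$ is an arc. So Proposition \ref{radius} and Lemma \ref{slope} give $\alpha\CR_\lambda=\CR_\lambda$, and hence $\alpha\CR=\CR$. By \S\ref{germs} the claim follows, and the subcover defined by $x(\bs)$ is small too.

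Suppose first that $A_1=0$. The cover of $\CV$ with function field $\CC(\xi,x)$ is defined over $\CC$, and by case (b) also over $\ol F$. So it is defined over $C_F$. Thus $\CC(\xi,x)=\CC(\xi,x_0)$ with $x_0$ algebraic over $C_F(\xi)\subseteq F$, and $x\in\ol F\CC$.

Now suppose that $A_1\neq0$, and put $E=\ol{F_0(P_2,P_3)}$. Let $D$ be the branch divisor of the cover of $A_{1,E}$ with function field $E(P_1,x)$. By case (a), $D-P_1$ is small. If $D$ were non-empty, we would have $P_1\in D-\theta$ for some $\theta\in A_1(\ol F)$, although $P_1$ is generic over $F\CC$. So the cover is \'etale by purity, and it is an isogeny by the Serre--Lang theorem. Hence $x\in E(Q)$ for a division point $Q$ of $P_1$. By (CW) and (G), $x\in\FF_p(u,Q)^\perf$ with $u$ in $E\cap\CK$. By the case $A_1=0$, applied to $(P_2,P_3)$, the tuple $u$ lies in $\ol F\CC$. So $x\in\ol F\CC(\wt P)$.
\end{proof}

\section{Removing the twists}\label{twists}
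We now sharpen Proposition \ref{core} in the absence of finite-field factors. We begin with a version which allows an auxiliary extension of large genus.

\begin{lemma}\label{relative}
Let $\eta$ be a scale. Let $Q_0\in H(\bK)$ and $R\in G(\bK)$ be points of height $O(\eta)$ on admissible varieties, with $Q_0$ generic over $E=\ol{F(R)}$. Let $Y\to H$ be a cover over $\ol F$ whose branch divisor $D$ has finite stabilizer. Let $y\in Y(\Omega)$ have image $Q$, where $NQ-Q_0\in H(\ol F)$ for some $N\geq1$. Suppose that $y$ is algebraic over $F_0(Q_0,R)$, and is defined over $\CK(u)$ for a tuple $u$ in $\ol{F_0(R)}$. Then $H^\tl=0$, and the germ of $(Q,y)$ over $\ol F$ is horizontal.
\end{lemma}
\begin{proof}
Write the coordinates of $y$ in a basis of $\CK(u)/\CK$ consisting of monomials in $u$. By Cramer's rule, the coefficients are rational functions of the conjugates of $y$ and $u$. So they lie in $\CK\cap\ol{F_0(Q_0,R)}$. By Proposition \ref{core}, $y$ is defined over $E\CC(\wt Q_0)$.

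By Proposition \ref{ML}(2), applied over the $t$-field $E\cap\bK^\sep$, the locus of $Q$ over $\ol{E\CC}$ is a coset $Q+H_1$. It is a geometric generic fibre of $H\to H/H_1$, since $Q$ is generic over $\ol F$. The cover of this coset defined by $y$ is dominated by an isogeny, so it is \'etale. The geometric components of the generic fibre of $Y\to H/H_1$ are conjugate, and \'etale covers are insensitive to purely inseparable extensions of the base field. So $Y$ is \'etale over the generic fibre of $H\to H/H_1$. Then $H_1$ stabilizes $D$, and $H_1=0$.

By Proposition \ref{ML}(1), $Q_0$ lies in $H(E)+H^\co(\CC)$, and hence so do $Q$ and all division points of $Q_0$. Since $Q_0$ is generic over $E$, we get $H^\tl=0$. Moreover $y$ is defined over $E\CC$, so Lemma \ref{horizontal} applies. The germs over $E$ and over $\ol F$ agree, because $Q$ is generic over both.
\end{proof}

For the rest of this section, let $A=A^\tl\times A^\co$ be as in Lemma \ref{deeppart}, with all geometric endomorphisms defined over $K$. Up to $K$-isogeny, these conditions pass to subvarieties and quotients.

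A \emph{block} is a subfield of $\Omega$ of one of the following two forms:
\begin{itemize}
\item $\ol{F_0(R)}$, where $R$ is a $\bK$-point of a variety satisfying the conditions on $A$; here we put $m=0$;
\item $\ol{\bk(\sigma^mR)}$, where $m$ is infinite, $R\in A'_m(\bK)$, and $A'$ is defined over $k$ and has no finite-field factor.
\end{itemize}
Its \emph{width} is $h(R)+1$. Since $\sigma^m$ commutes with $\Aut(\Omega/\bK)$, an element $u$ of a block of width $O(\beta)$ has $g(u)=g(\sigma^{-m}u)=O(\beta)$. For $P\in A(\bK)$ and $\beta\ge1$ in ${}^*\mathbb R$, let $\mathcal N(P,\beta)$ be the compositum of $\ol F_0(\wt P)$ and all blocks of width $O(\beta)$ contained in $\ol{F_0(P)}$. This is a perfect field. By Lemma \ref{rigid},
\begin{equation}\label{widthone}
\mathcal N(P,1)=\ol F_0(\wt P).
\end{equation}

\begin{proposition}\label{width}
Let $P\in A(\bK)$. If $x\in\ol{F_0(P)}$ and $g(x)=O(\beta)$, then $x\in\mathcal N(P,\beta)$.
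\end{proposition}
\begin{proof}
We use induction on $\dim A$. The statement is invariant under isogeny. Put $\eta=h(P)+1$. If $\eta=O(\beta)$, then $\ol{F_0(P)}$ is itself a block of width $O(\beta)$. So assume $\beta=o(\eta)$. By Proposition \ref{coset} we may assume $A=H\times A'$ and $P=(P_H,P')$, where $H\ne0$, the point $P'$ is small at the scale $\eta$, and $P_H$ is generic over $\ol F_\eta$. Put $E=\ol{F_0(P')}$. After replacing $x$ by some $x^{p^n}$, the field $E(P_H,x)$ defines a cover $Y\to H$ over $E$. Let $D$ be its branch divisor.

\medskip\noindent
\textbf{Step 1.} Suppose that $D$ is stabilized by an abelian subvariety $H_0\ne0$ of $H$. This includes the case $D=\emptyset$. Up to isogeny, write $P=(P_0,P'')$ in $H_0\times(A/H_0)$. The coset $P_H+H_0$ misses $D$. So $x\in\ol{F_0(P'')}(Q)$ for a division point $Q$ of $P_0$. By (CW) and (G), $x\in\FF_p(u,Q)^\perf$ with $u$ in $\ol{F_0(P'')}$ and $g(u)=O(\beta)$. The induction hypothesis for $P''$ finishes this case.

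\medskip\noindent
\textbf{Step 2.} From now on $D$ has finite stabilizer. By Lemma \ref{relative} at the scale $\eta$, with $R=P'$, the variety $H$ is defined over $k$ and the germ of $(P_H,x)$ is horizontal. It is not defined over $\bk$, because $D-P_H$ is not. Let $m$ be a depth of the germ, and put $\omega=\eta/p^m$. Lemma \ref{centre}, applied to $P_H$, $D$ and $E$, gives $a$, $N$ and $Q_0\in H_m(\bK)$. Lemma \ref{deeppart} gives a point $R'$ with $E\cap\Omega_m=\ol{\bk(\sigma^mR')}$.

The translate of the cover $Y$ by $-a$ is defined over $E$. It is also defined over $\Omega_m$, being the translate of the germ by $P_H-a$. So it has a model $Y_0$ over $E\cap\Omega_m$. Let $y\in Y_0(\Omega)$ be the tautological point over $P_H-a$. Then
$$E(y)=E(P_H,x).$$
The point $y$ is defined over the block $\ol{\bk(\sigma^mQ_0,\sigma^mR')}\subseteq\ol{F_0(P)}$, which has width $O(\omega+1)$.

Suppose that $\omega=O(\beta)$. By (G), $x\in\FF_p(u,y)^\perf$ with $u$ in $E$ and $g(u)=O(\beta)$. The induction hypothesis for $P'$ finishes this case.

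\medskip\noindent
\textbf{Step 3.} It remains to exclude the case $\beta=o(\omega)$. Then $\omega$ is a scale and $x\in\CK_\omega$. By (G), $y$ is defined over $\FF_p(u,P_H,x)^\perf$ with $u$ in $E$ and $g(u)=O(\omega)$. By induction, $u$ lies in $\mathcal N(P',\omega)$. By (CW), $\ol F_0(\wt{P'})\subseteq\CK_\omega$. So $y$ is defined over $\CK_\omega(u_1,\dots,u_r)$, where each $u_j$ lies in a block in $E$ of width $O(\omega)$, given by a pair $(m_j,R_j)$. As Frobenius commutes with $\Aut(\Omega/\bK)$, the point $y'=\sigma^{-m}y$ is defined over
$$\CK_\omega(\sigma^{-m_1}u_1,\dots,\sigma^{-m_r}u_r).$$

We apply Lemma \ref{relative} at the scale $\omega$ to the cover $\sigma^{-m}Y_0\to H_m$, the point $y'$, and $R=(R',R_1,\dots,R_r)$. The cover is defined over $\ol F_\omega$, since $\sigma^{-m}(E\cap\Omega_m)\subseteq\ol F_\omega$. The only hypothesis left to check is that $Q_0$ is generic over $\ol{F_\omega(R)}$.

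First, $Q_0$ is generic over $\ol F_\omega$, because $P_H$ is generic over $\ol F_\eta\supseteq\sigma^m\ol F_\omega$. Next, the points $\sigma^mR'$ and $\sigma^{m_j}R_j$ are defined over $E$, so they have height $o(\eta)$. Hence $R'$ is small at the scale $\omega$, and so is $R_j$ unless $m-m_j$ is positive and infinite. Let $R''\in G''(\bK)$ be the tuple of the $R_j$ for which $m-m_j$ is positive and infinite. By Lemma \ref{rigid}, $H_m$ and $G''$ have no common isogeny factor. By Proposition \ref{coset}, the locus of $(Q_0,R'')$ over $\ol F_\omega$ is a coset, and hence a product. This gives the required genericity.

We conclude that the germ attached to $y'$ is horizontal. But this germ is the image under $\sigma^{-m}$ of the germ of $(P_H,x)$. This contradicts the choice of $m$.
\end{proof}

\section{Proof of the main theorems}\label{final}
We return to an arbitrary extension $K/k$ as in \S\ref{results}. Let $t_1,\dots,t_d$ be a separating transcendence basis. We measure heights on the normalization $V$ of $\PP^d_k$ in $K$, polarized by $\mathcal O(1)$. The points of a set of bounded height have homogeneous coordinates in one finite-dimensional $k$-subspace of $K$, because an effective divisor of bounded degree on $V$ is contained in the pull-back of a hypersurface of bounded degree.

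\begin{lemma}\label{bounded}
Let $f\colon X\to A$ be finite, and let $\Sigma\subseteq X(K)$ have bounded height. Then there are $T_i$ and $\varphi_i\colon T_{i,K}\to Z_i\subseteq X$ as in Theorem \ref{main}, satisfying \textup{(1)}, such that $\Sigma\cap Z_i$ is dense in $Z_i$ and $\Sigma\subseteq\bigcup_i\varphi_i(T_i(k))$.
\end{lemma}
\begin{proof}
By the remark above, $\Sigma$ is the image of a set of $k$-points of a projective space under a linear projection $\varphi$ defined over $K$. Let $S$ be an irreducible component of the closure of this set. It is geometrically integral. By noetherian induction, it suffices to cover the images of the $k$-points of some dense open subset of $S$.

Let $\tau\colon A_{0,K}\to A$ be the $K/k$-trace. Its kernel is infinitesimal \cite{Con}. The map $f\circ\varphi$ factors through the Albanese variety of $S_K$. So $f\circ\varphi=a+\tau\circ\psi$, with $a\in A(K)$ and $\psi\colon S\dashrightarrow A_0$ defined over $k$. Let $Z=\ol{\varphi(S_K)}$, and let $k_1\subseteq k(S)$ be the function field of $\ol{\psi(S)}$. The field $K(Z)k_1$ is finite over $Kk_1$ and purely inseparable over $K(Z)$. Since $K/k$ is regular, the separable closure of $Kk_1$ in it is $Kk_2$ for some $k_2\subseteq k(S)$, and $K(Z)k_1\subseteq Kk_3$, where $k_3=k(S)\cap k_2^\perf$.

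Let $T$ be the normalization of $\ol{\psi(S)}$ in $k_3$. Then $T_K$ is normal and finite over $A$, and $K(T)/K(Z)$ is purely inseparable. As $f$ is finite, $T_K\dashrightarrow Z$ is a finite morphism. Finally, $\varphi$ factors through the $k$-map $S\dashrightarrow T$.
\end{proof}

\head{Reduction to one variable}
It remains to prove the height bound in Theorem \ref{main}, and Theorem \ref{main2}. For these we may assume $k=\ol k$ and $d\geq1$, replace $K$ by a finite extension, and compose $f$ with an isogeny. (The arguments do not need $X$ to stay integral.) So let $A=A^\tl\times A^\co$, where $A^\co$ is defined over $k$, no simple factor of $A^\tl_{\ol K}$ is isogenous to a variety over $k$, and all geometric endomorphisms are defined over $K$.

Let $\lambda_2,\dots,\lambda_d$ be indeterminates, and put
$$K'=K(\lambda_2,\dots,\lambda_d),\qquad k'=k(\lambda_j,\ t_j-\lambda_jt_1:\ 2\le j\le d).$$
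Then $K'$ is the function field over $k'$ of the preimage in $V$ of the generic line of $\PP^d$. By Bertini's theorem $K'/k'$ is regular, and the same holds for every finite separable extension of $K$. The height of the one-variable function field $K_1=K'\ol{k'}$ over $\ol{k'}$ restricts to the height of $K/k$.

The variety $A^\tl$ stays traceless for $K_1/\ol{k'}$. Otherwise, for a prime $\ell\neq p$, the $\ell$-power torsion of a simple factor would generate a finite extension of $K_1$. By Bertini it would generate a finite extension of $K$, contrary to Lang--N\'eron.

We now use the preceding sections for $K_1/\ol{k'}$, with $t=t_1$. On $K'$ we have
$$\partial=\frac{\partial}{\partial t_1}+\sum_{j\ge2}\lambda_j\frac{\partial}{\partial t_j}.$$
Given a sequence $x_n\in X(K)$, let $x\in X({}^*K)\subseteq X(\bK)$ be its limit point, and put $P=f(x)$.

\begin{lemma}\label{spread}
Suppose that $x$ lies in the closure of the image of a non-constant rational map $W\dashrightarrow X_\Omega$. If $W$ is an abelian variety, then $x_n\in\Sp(X)$ for almost all $n$. If $W$ is defined over a field algebraically independent of $K$ over $k$, then $x_n\in\Sp^+(X)$ for almost all $n$.
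\end{lemma}
\begin{proof}
Spread the map out over a $\ol K$-variety $S'$. For any dense set of points of $S'(\ol K)$, the Zariski closure of the images of the fibres contains $x$, hence almost all $x_n$. In the second case the family of sources is pulled back from a $k$-variety $S$ by a dominant map $S'\to S_{\ol K}$. The points above $S(k)$ are dense, and their fibres are defined over $k$.
\end{proof}

\head{Proof of Theorem \ref{main}}
Suppose that $x_n\in(X\setminus\Sp(X))(K)$ have heights tending to infinity, and put $\eta=h(P)$. By Proposition \ref{width} and \eqref{widthone}, $x$ is defined over $\ol F_0(Q)$ for some division point $Q$ of $P$. By Proposition \ref{coset}, the locus of $P$ over $\ol F$ is a coset of positive dimension, and hence so is that of $Q$. Thus $x$ lies in the image of a non-constant rational map from an abelian variety. This contradicts Lemma \ref{spread}. So the height is bounded, and Lemma \ref{bounded} gives the rest. \qed

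\head{Proof of Theorem \ref{main2}}
Suppose that $x_n\in(X\setminus\Sp^+(X))(K)$ are pairwise distinct. If $h(x)$ is finite, then $x$ is defined over the compositum of $K$ and ${}^*k$, and it is not algebraic over $K$. So it is the image of the generic point of a $k$-variety under a non-constant rational $K$-map. This contradicts Lemma \ref{spread}.

Hence $\eta=h(x)$ is a scale. By Proposition \ref{core}, $x$ is defined over $\ol F\CC(\wt P)$. If $P$ were not algebraic over $F\CC$, its locus over $\ol{F\CC}$ would be a coset of positive dimension, and Lemma \ref{spread} would give a contradiction as before. So by Proposition \ref{ML}, $P\in A(F)+A^\co(\CC)$, and $x$ is defined over $\ol F\CC$. Let $Y$ be the locus of $x$ over $\ol F$. It has positive dimension. By Lemma \ref{horizontal}, the germ of $(P^\co,x)$ over $\ol F$ is horizontal, where $P^\co$ is the component of $P$ in $A^\co$.

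Let $\ol{k(\mu)}\subseteq\CC$ be the smallest algebraically closed field of definition of this germ over $k$. The variety $Y_\Omega$ is generically purely inseparable over a variety defined over $\ol{k(\mu)}$, so it is dominated by a Frobenius twist of that variety. By Lemma \ref{spread}, it suffices to show that $\mu$ is algebraically independent of $K$ over $k$.

Let $\Theta$ be the separable closure of ${}^*K'$ in $\Omega$. The $t_j$ and $\lambda_j$ form a $p$-basis of $\Theta$. Let $\Theta_0\supseteq{}^*K$ be the subfield killed by all Hasse derivatives in the $\lambda_j$. Let $S\subseteq{}^*(k'[t_1])$ be the ring of elements of degree $o(\eta)$ in $t_1$. A Hasse derivative of order $i$ in the $\lambda_j$ raises this degree by at most $i$, so it preserves $S$. Hence $\Frac\,S$ and $\Theta_0$ are linearly disjoint over their intersection, and the locus of $x$ over $\Frac\,S$ is defined over $\Theta_0$.

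The field $\ol F$ is algebraic over the ring defined like $S$, with $\ol{k'}$ in place of $k'$. Since $K'$ and $\ol{k'}$ are linearly disjoint over $k'$, coordinates of $x$ which are algebraically dependent over that ring are already dependent over $S$. So $Y$ is a geometric component of the locus of $x$ over $\Frac\,S$. Thus $Y$ and the germ are defined over $\ol{\Theta_0}$. After replacing $\mu$ by some $\mu^{p^n}$, we may assume that $\mu$ lies in $\Theta_0\cap\CC$.

An element of $\Theta_0\cap\CC$ is killed by $\partial$, by the $\partial/\partial\lambda_j$, and by their commutators, hence by all the $\partial/\partial t_j$. So it is a $p$-th power in $\Theta$, and its root lies again in $\Theta_0\cap\CC$. This field is therefore perfect. The $t_j$ are $p$-independent in $\Theta$, so they are algebraically independent over any perfect subfield. This finishes the proof. \qed

\medskip
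We end by checking that the hypothesis of Theorem \ref{main} is needed. Identities of the kind used below appear in \cite{CUV}.

\begin{example}\label{example}
Suppose that $K\ne k$ and that $A$ has a finite-field factor. Choose a finite field $\FF_q$, a prime $\ell\mid q-1$, and a curve $C/\FF_q$ of genus at least $2$ with a non-constant map $C_{\ol K}\to A_{\ol K}$ and a separating function $u$. After finite extensions of $k$ and $K$, the map is defined over $K$, and there is $\xi\in C(K)$ with $t=u(\xi)\notin\ol k$. Let $X$ be the normalization of $C^3_K$ in the extension
$$y^\ell=\frac{u(z_3)-u(z_2)}{t-u(z_1)}.$$
Then $X$ is finite over $A^3$, and $\Sp(X)=\emptyset$. Let $\Phi$ be the $q$-Frobenius of $C$. At the point $(\Phi^a\xi,\Phi^{a+b}\xi,\Phi^b\xi)$, the right-hand side equals $(t-t^{q^a})^{q^b-1}$, so this point lifts to $X(K)$. Distinct monomials of bounded degree in $t,t^{q^a},t^{q^b},t^{q^{a+b}}$ have distinct degrees when $a$ and $b-a$ are large. Hence $X(K)$ is Zariski dense.

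Suppose that $T_{\ol K}\dashrightarrow X_{\ol K}$ is dominant, with $T$ normal and projective over $\ol k$. Each $z_i$, viewed in the Jacobian of $C$, is a translate of a map defined over $\ol k$. As $C$ has finite stabilizer, $z_i$ is itself defined over $\ol k$. The zeros of $t-u(z_1)$ on $T_{\ol K}$ are then prime divisors not defined over $\ol k$, and their multiplicities are powers of $p$. The numerator has no zero or pole along them, so the right-hand side is not an $\ell$-th power. Thus no constant variety dominates $X$, and the conclusion of Theorem \ref{main} fails.
\end{example}

\end{document}
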